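\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title{A proof of the Bollob\'as--Scott conjecture on\\ judicious partitions of uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bollob\'as and Scott conjectured in 1997 that every $r$-uniform hypergraph with $m$ edges has a partition into $k$ classes, each spanning at most $m/k^r+o(m)$ edges. This was known for $r\le3$. We prove the conjecture for all $r$ and $k$, with error term $O(m^{1-1/r})$. For $r\ge21$ we show that no error term is needed: each class can be made to span at most $m/k^r$ edges, for all $m$ and $k$ and for arbitrary nonnegative edge weights. We also show that the analogous conjecture for non-uniform hypergraphs is false.
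\end{abstract}

\section{Introduction}

A judicious partition problem asks for one vertex partition that controls several quantities at once. The basic question is whether they can all be made as good as their expectations in a random partition. For a hypergraph $H$, let $e(X)$ be the number of edges contained in $X$, and put
\[
g_k(H)=\min_{V(H)=V_1\sqcup\dots\sqcup V_k}\ \max_i e(V_i).
\]
If $H$ is $r$-uniform with $m$ edges, each class of a random partition spans $m/k^r$ edges on average. Large complete hypergraphs show that the constant $1/k^r$ cannot be improved.

\begin{conjecture}[Bollob\'as and Scott \cite{BS97}; see also \cite{BS02,Scott}]
For fixed $r\ge3$ and $k\ge2$, every $r$-uniform hypergraph $H$ with $m$ edges satisfies $g_k(H)\le m/k^r+o(m)$.
\end{conjecture}

\paragraph{Previous results.}
For graphs, Bollob\'as and Scott \cite{BS99} proved $g_k\le m/k^2+O(\sqrt m)$, and the error term is necessary. They proved the conjecture for $r=3$ with error $O(m^{6/7})$ \cite{BS97}. Lin and Zeng \cite{LZ1} recently improved this error to $O(m^{2/3})$, as suggested by Scott \cite{Scott}. For $r\ge4$ there are partial results \cite{BS97,HWY} and the error-free bound $m/(r(k-1)+1)$ \cite{LZ2}, but the conjecture has remained open, even for $k=2$; see \cite{LZ1,LZ3}.

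\paragraph{New results.}
We prove the conjecture in all remaining cases.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that, for all $r\ge4$ and $k\ge2$, every $r$-uniform hypergraph $H$ with $m$ edges satisfies
\[
g_k(H)\le \frac m{k^r}+C_0\,m^{1-1/r}.
\]
\end{theorem}

For all but finitely many $r$ we prove more than was conjectured.

\begin{theorem}\label{thm:exact}
Let $r\ge21$ and $k\ge2$. Every $r$-uniform hypergraph $H$ with $m$ edges satisfies
\[
g_k(H)\le \frac m{k^r}.
\]
The same holds for nonnegative edge weights of total $m$. If $k$ is a power of two, $r\ge14$ suffices.
\end{theorem}

\paragraph{The method.}
The usual approach is to partition the vertices of large degree first, and then to partition the others at random with a suitable bias. Lee, Loh and Sudakov \cite{LLS} used it for directed graphs, and pointed out that the two steps have to be coordinated. (Their conjecture on directed graphs was recently proved in \cite{cuts}.) We produce the partition of the large vertices and the bias by a single random process.

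Vertices arrive at independent uniform times in $[0,1]$, and we stop when the arrived set meets enough edges. The stopping time serves as the bias. Conditioning on the arrival of a given edge makes the process stop sooner, which works in our favour. The obstacle is the overshoot at the last step. We cancel it by sometimes stopping early and adding one more vertex, with probabilities chosen so that a Wald-type inequality holds with no overshoot term (Lemma~\ref{lem:wald}). For large $r$, the gain from stopping sooner pays for this vertex. For small $r$, we pay for only a fraction of it, and then round it by changing the bias.

Random arrival times were used for hypergraph colouring by Pluh\'ar \cite{Pluhar} and by Cherkashin and Kozik \cite{CK}. Our early stopping rule was suggested by Lorden's bound on the overshoot of a renewal process \cite{Lorden}. Vertices of small degree are handled by pipage rounding \cite{AS}; related rounding arguments appear in \cite{LZ1,LZ3}.

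We write $x_+=\max(x,0)$, $S+v=S\cup\{v\}$, $S-v=S\setminus\{v\}$ and $0^0=1$. Degree and maximum degree are denoted by $d(v)$ and $\Delta$. In a weighted hypergraph, all edges are counted with their weights.

\section{Reduction to two classes}

Throughout the paper,
\[
r\ge4,\qquad p\in\{\tfrac13\}\cup[\tfrac25,\tfrac12],\qquad q=1-p,\qquad b=q^r .
\]

\begin{proposition}\label{prop:split}
Let $H$ be an $r$-uniform hypergraph on $V$ with nonnegative edge weights of total $m$. There is a partition $V=V_1\sqcup V_2$ with
\[
e(V_1)\le p^rm+E,\qquad e(V_2)\le q^rm+E
\]
in each of the following cases.
\begin{itemize}
\item[(a)] $E=0$, and either $r\ge21$, or $r\ge14$ and $p=1/2$.
\item[(b)] $4\le r\le20$ and $E=\Delta(H[A])+\max_{v\notin A}d(v)$, where $A\subseteq V$ is arbitrary and an empty maximum is $0$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:exact}]
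Put $k_1=\lfloor k/2\rfloor$ and $k_2=k-k_1$. Then $p=k_1/k$ is an allowed value. Apply Proposition~\ref{prop:split}, and recursively split $H[V_i]$ into $k_i$ classes. Part (a) gives Theorem~\ref{thm:exact}, and hence Theorem~\ref{thm:main} for $r\ge21$.

Let $r\le20$ and let $H$ be unweighted. Take $A=\{v:d(v)>rm^{1-1/r}\}$. Then $|A|\le m^{1/r}$ and $\Delta(H[A])\le|A|^{r-1}$, so $E\le(r+1)m^{1-1/r}$. Since $k_i/k\ge1/3$, it follows that
\[
\frac{e(V_i)^{1/r}}{k_i}\le\frac{m^{1/r}}k+\frac{3^r}{k_i}.
\]
Along a branch of the recursion, each step multiplies the number of classes by at most $2/3$. The last terms therefore sum to at most $3^{r+1}$. Thus $g_k(H)\le(m^{1/r}/k+3^{r+1})^r$, which proves Theorem~\ref{thm:main} since $r\le20$.
\end{proof}

\section{The stopping rule}

Assume $m>0$ and fix $A\subseteq V$; for part (a) we will take $A=V$. For $f\subseteq A$ with $|f|\le r$, let $\pi_fm$ be the weight of the edges whose intersection with $A$ is $f$. Thus $\sum_f\pi_f=1$. For $S\subseteq A$ and $t\in[0,1]$ put
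\[
F(S,t)=\sum_{f\subseteq S}\pi_f\,t^{r-|f|},\qquad
G(S,t)=\sum_{f\cap S=\emptyset}\pi_f\,(1-t)^{r-|f|}.
\]
Suppose that $V_1$ consists of $S$ together with each vertex outside $A$ independently with probability $t$, and $V_2=V\setminus V_1$. Then $\E e(V_1)=mF(S,t)$ and $\E e(V_2)=mG(S,t)$.

Let $\tau_v$, $v\in A$, be independent uniform \emph{arrival times} in $(0,1)$, and put $S_t=\{v:\tau_v\le t\}$. We ignore null events. For a function $\Phi(S,t)$ define
\[
\Lambda\Phi(S,t)=\sum_{v\in A}\bigl(\Phi(S,t)-\Phi(S+v,t)\bigr)-(1-t)\,\partial_t\Phi(S,t),
\]
where $\partial_t$ is the right derivative. We apply $\Lambda$ only to functions that are continuous and piecewise smooth in $t\in[0,1)$. A vertex that has not arrived by time $t$ arrives at rate $1/(1-t)$. So for every $B\subseteq A$,
\begin{equation}\label{eq:gen}
(1-t)\,\partial_t\,\E\,\Phi(B\cup S_t,t)=-\E\,\Lambda\Phi(B\cup S_t,t).
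\end{equation}
Uniformity enters through the identity $\Lambda G=rG$, which holds term by term.

Define $R=(G-b)_+$ and
\[
\eta_v(S,t)=\frac{(b-G(S+v,t))_+}{rb},\qquad
\varphi(S,t)=\begin{cases}1-\sum_{v\in A}\eta_v(S,t)&\text{if }G(S,t)>b,\\ 0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:phi}
We have $rb\,\varphi=(\Lambda-r)R$ and $0\le\varphi\le1$. The function $\varphi$ is nonincreasing in $S$ and in $t$.
\end{lemma}

\begin{proof}
If $G\le b$, both sides of the identity vanish. Suppose $G>b$, and put $d_v=G(S,t)-G(S+v,t)$ and $d_0=-(1-t)\partial_tG$. These numbers are nonnegative, and $d_0+\sum_vd_v=rG$. Hence
\[
(\Lambda-r)R=d_0+\sum_v\min(d_v,R)-rR=rb-\sum_v(d_v-R)_+=rb\,\varphi .
\]
Since $d_v\le G$ and $R\le G$, we have $\min(d_v,R)\ge d_vR/G$ and $d_0\ge d_0R/G$. The second expression is therefore nonnegative. Finally, $G$ is nonincreasing and each $\eta_v$ is nondecreasing, so $\varphi$ is nonincreasing.
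\end{proof}

For $B\subseteq A$, the function $t\mapsto\varphi(B\cup S_t,t)$ is nonincreasing, right-continuous and zero near $t=1$. So there is a random time $\sigma_B\in[0,1)$ with
\[
\PP(\sigma_B>t\mid\tau)=\varphi(B\cup S_t,t).
\]
Write $\sigma=\sigma_\emptyset$ and $z(t)=b(1-t)^{-r}$.

\begin{lemma}\label{lem:wald}
For every $B\subseteq A$ we have $\E z(\sigma_B)\le\max\{b,G(B,0)\}$. In particular, $\E z(\sigma)\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:gen} and Lemma~\ref{lem:phi},
\[
\partial_t\bigl[(1-t)^{-r}\,\E R(B\cup S_t,t)\bigr]=-rb(1-t)^{-r-1}\,\E\varphi(B\cup S_t,t)=-z'(t)\,\PP(\sigma_B>t).
\]
As $R\ge0$, we get $\E z(\sigma_B)=b+\int_0^1z'(t)\,\PP(\sigma_B>t)\,dt\le b+R(B,0)$.
\end{proof}

We now realize $\sigma$ together with a set $S$ and, usually, a \emph{last vertex} $v^*$. Let $T$ be the first time at which $G(S_t,t)\le b$. On $[0,T)$, the functions $\eta_v(S_t,t)$ are nondecreasing and have sum at most $1$. Regard them as distribution functions, allowing an atom at $0$. Given the arrival times, choose the outcome as follows.
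\begin{itemize}
\item \emph{Early stop.} For $v\in A$ and $t\in[0,T)$, with probability $d\eta_v(S_t,t)$, set $\sigma=t$, $S=S_t$ and $v^*=v$.
\item With the remaining probability, set $\sigma=T$. If a vertex arrives at time $T$, call it $v^*$ and set $S=S_T-v^*$. Otherwise set $S=S_T$; in this case there is no last vertex.
\end{itemize}
This gives $\sigma$ the required conditional law. If there is no last vertex, then $G(S,\sigma)\le b$. If there is one, then $G(S+v^*,\sigma)\le b<G(S,\sigma)$, and we define $\xi^*\in[0,1)$ by
\begin{equation}\label{eq:xi}
(1-\xi^*)\,G(S+v^*,\sigma)+\xi^*\,G(S,\sigma)=b .
\end{equation}
So only a fraction $1-\xi^*$ of the last vertex is needed to bring $G$ down to $b$.

\section{The contribution of one edge}

Fix $\ell\in\{r-2,r-1\}$ and a continuous, concave, nonincreasing function $c:[0,1]\to[0,1]$ with $c(0)=1$. We think of $c(\xi^*)$ as the price of the last vertex. Put
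\[
C(\xi)=2\int_0^\xi c,\qquad \mu=\max_\xi\ \xi c(\xi),\qquad \kappa=C(1)-2\mu .
\]
Since $\xi c(\xi)\le C(\xi)/2$, we have $\kappa\ge0$. For $e\subseteq A$ with $|e|\le r$, define
\[
X_e=\begin{cases}
\sigma^{r-|e|}&\text{if }e\subseteq S,\\
c(\xi^*)\,\sigma^{r-|e|}&\text{if }v^*\in e\subseteq S+v^*\text{ and }|e|\le\ell+1,\\
0&\text{otherwise.}
\end{cases}
\]
Let $w\ge0$ be a bounded continuous function on $[0,1)$, to be chosen later. Put
\[
a(t)=\frac{w(t)\,t^{r-1}(1-t)^r}{r\,p^rq^r},\qquad J(t)=\ell\int_t^1\frac{a(t')}{t'}\,dt',
\]
\[
a^*=\sup a,\qquad L=\sup\,(2a+J),\qquad \Theta=\mu L+\kappa a^* .
\]

\begin{lemma}\label{lem:key}
For every $e\subseteq A$ with $|e|\le r$,
\[
\E[w(\sigma)X_e]\le\E[w(\sigma_e)\,\sigma_e^{\,r}]+p^r\,\Theta\,\bigl(1-G(e,0)\bigr).
\]
\end{lemma}

\begin{proof}
Let $n=|e|$ and $Y_t=S_t\setminus e$. The process $(Y_t)$ is independent of the arrival times in $e$. Outcomes with $\sigma=0$ have $X_e=0$, and we disregard them.

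First consider outcomes in which all vertices of $e$ arrive strictly before $\sigma$. After the last of these arrivals, $S_t=Y_t\cup e$. So on the remaining time interval, $\sigma$ and $\sigma_e$ have the same law given $\tau$. The conditional law of $\sigma_e$ depends only on $(Y_t)$, and all of $e$ arrives before time $t$ with probability $t^n$. These outcomes therefore contribute $\E[w(\sigma_e)\sigma_e^{\,r}]$.

In every other outcome with $X_e>0$, one of the following holds for some $u\in e$.
\begin{itemize}
\item[(i)] $u$ is the last vertex of $e$ to arrive, and $\tau_u=\sigma$.
\item[(ii)] There is an early stop with $v^*=u$, and all of $e-u$ arrives strictly before $\sigma$.
\item[(iii)] There is an early stop with $v^*=u$, the last vertex of $e-u$ arrives at time $\sigma$, and $2\le n\le\ell+1$.
\end{itemize}
Let $\gamma_u=\sum_{f:\,f\cap e=\{u\}}\pi_f$. Then $\sum_{u\in e}\gamma_u\le1-G(e,0)$. It suffices to fix $u$ and show that (i)--(iii) contribute at most $p^r\Theta\gamma_u$.

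\medskip\noindent\emph{Notation.}
For $Y\subseteq A\setminus e$ and $t<1$, put
\[
g=G(Y\cup e,t),\qquad \delta=G(Y\cup(e-u),t)-g,\qquad \xi=\min\{1,(b-g)_+/\delta\},
\]
with $\xi=1$ if $\delta=0$. Explicitly, $\delta$ is the sum of $\pi_f(1-t)^{r-|f|}$ over all $f$ with $f\cap e=\{u\}$ and $f\cap Y=\emptyset$. Thus $g$ and $\delta$ are nonincreasing in $(Y,t)$, and $\xi$ is nondecreasing. For fixed $Y$, the function $\delta$ is either positive or identically zero.

Let $\Lambda'$ be defined like $\Lambda$, on the ground set $A\setminus e$. Then
\[
\Lambda'\delta=(r-1)\delta,\qquad \E\,\delta(Y_t,t)=(1-t)^{r-1}\gamma_u .
\]
For a function $\chi(Y,t)$ write $\chi^v=\chi(Y+v,t)$. The first identity gives
\begin{equation}\label{eq:D}
\mathcal D\chi:=\sum_{v\in A\setminus e}\delta^v(\chi^v-\chi)+(1-t)\,\delta\,\partial_t\chi=(r-1-\Lambda')(\delta\chi).
\end{equation}
Inside expectations below, all these functions are evaluated at $(Y_t,t)$.

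\medskip\noindent\emph{Case (i).}
Given arrival times with $u$ last in $e$ and $\tau_u=t$, the probability that $\sigma=t$ is
\[
\varphi(Y_t\cup(e-u),t)-\varphi(Y_t\cup e,t).
\]
We have $R(Y\cup(e-u),t)-R(Y\cup e,t)=\delta(1-\xi)$. This is also the term $v=u$ of $\Lambda R(Y\cup(e-u),t)$. By Lemma~\ref{lem:phi} and \eqref{eq:D}, the probability above equals
\[
\frac1{rb}\,(\Lambda'-r+1)\bigl(\delta(1-\xi)\bigr)=\frac{\mathcal D\xi}{rb}.
\]
This vanishes if $\delta=0$, so suppose $\delta>0$ and $\sigma=t$. If $g>b$, then $c(\xi)=c(0)=1$. If $g\le b$, then $t=T$, $v^*=u$ and $\xi^*=\xi$. In both cases $X_e\le c(\xi)t^{r-n}$. The other vertices of $e$ arrive before $t$ with probability $t^{n-1}$. So (i) contributes at most
\begin{equation}\label{eq:i}
\frac1{rb}\int_0^1w\,t^{r-1}\,\E\Bigl[\sum_v c(\xi)\,\delta^v(\xi^v-\xi)+(1-t)\,c(\xi)\,\delta\,\partial_t\xi\Bigr]dt .
\end{equation}

\medskip\noindent\emph{Case (ii).}
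As long as $S_t=Y_t\cup(e-u)$ and $t<T$, we have $g+\delta>b$, and hence
\begin{equation}\label{eq:eta}
rb\,\eta_u(S_t,t)=(b-g)_+=\delta\xi .
\end{equation}
Along the path $(Y_t,t)$ the function $\delta$ is nonincreasing. Hence $d(\delta\xi)\le\delta\,d\xi$, where at a jump $\delta$ takes its value after the jump. The probability that $e-u$ arrives before $t$ and $u$ after $t$ is $t^{n-1}(1-t)$. So (ii) contributes at most
\[
\frac1{rb}\,\E\int w\,t^{r-1}(1-t)\,c(\xi)\,\delta\,d\xi ,
\]
where $c(\xi)$ also takes its value after the jump. Since vertices arrive at rate $1/(1-t)$, this equals
\begin{equation}\label{eq:ii}
\frac1{rb}\int_0^1w\,t^{r-1}\,\E\Bigl[\sum_v c(\xi^v)\,\delta^v(\xi^v-\xi)+(1-t)\,c(\xi)\,\delta\,\partial_t\xi\Bigr]dt .
\end{equation}

We now add \eqref{eq:i} and \eqref{eq:ii}. Concavity of $c$ gives
\[
\bigl(c(\xi)+c(\xi^v)\bigr)(\xi^v-\xi)\le C(\xi^v)-C(\xi),
\]
so the two square brackets sum to at most $\mathcal D(C(\xi))$. Define
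\[
N(t)=(1-t)^{1-r}\,\E[\delta\,C(\xi)].
\]
Then $0\le N\le C(1)\gamma_u$. By \eqref{eq:gen} and \eqref{eq:D}, $N'(t)=(1-t)^{-r}\,\E\,\mathcal D(C(\xi))\ge0$. Therefore (i) and (ii) together contribute at most
\begin{equation}\label{eq:single}
p^r\int_0^1a(t)\,N'(t)\,dt .
\end{equation}

\medskip\noindent\emph{Case (iii).}
The last arrival time in $e-u$ has density $(n-1)t^{n-2}$, and $u$ arrives after $t$ with probability $1-t$. By \eqref{eq:eta}, the conditional probability of an early stop at that moment with $v^*=u$ is at most $\delta\xi/(rb)$. Put $N_1=\min(N,2\mu\gamma_u)$. Since $n-1\le\ell$ and $\xi c(\xi)\le\min(\mu,C(\xi)/2)$, case (iii) contributes at most
\begin{equation}\label{eq:double}
\frac{\ell}{rb}\int_0^1w\,t^{r-2}(1-t)\,\E[\delta\,\xi c(\xi)]\,dt
\le\frac{p^r}2\int_0^1(-J')N_1\,dt
=\frac{p^r}2\Bigl(J(0)N_1(0)+\int_0^1JN_1'\,dt\Bigr).
\end{equation}

\medskip\noindent\emph{Conclusion.}
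Both $N_1$ and $N_2=N-N_1$ are nonnegative and nondecreasing, with $N_1\le2\mu\gamma_u$ and $N_2\le\kappa\gamma_u$. The sum of \eqref{eq:single} and \eqref{eq:double} is thus at most
\[
p^r\Bigl(\frac L2\Bigl(N_1(0)+\int_0^1N_1'\Bigr)+a^*\int_0^1N_2'\Bigr)\le p^r(\mu L+\kappa a^*)\gamma_u . \qedhere
\]
\end{proof}

\section{The weight function}

Put $s=q/p\in[1,2]$ and
\[
\beta=\begin{cases}11/10&\text{if }p=1/3\text{ and }r\in\{4,5\},\\1&\text{otherwise,}\end{cases}
\qquad \alpha=s-\beta\ge0,\qquad w(t)=\bigl(1-\alpha(z(t)-1)\bigr)_+ .
\]
We use the rescaled variables $x=t/p$ and $y=(1-t)/q$, so that $z=y^{-r}$. The weighted AM--GM inequality gives $x^py^q\le px+qy=1$, that is,
\begin{equation}\label{eq:amgm}
xy^s\le1 .
\end{equation}

\begin{corollary}\label{cor:outcome}
Suppose that $\Theta\le\beta$. If $\beta>1$, suppose also that $G(e,0)>b$ for all $e\subseteq A$ with $|e|\le r$. Then $\sum_e\pi_eX_e\le p^r$ with positive probability.
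\end{corollary}

\begin{proof}
We first check that
\begin{equation}\label{eq:tangent}
w\,x^r\le1+\beta(z-1).
\end{equation}
By \eqref{eq:amgm}, $x^r\le z^s$. If $\beta=1$, convexity gives $w\le z^{-\alpha}=z^{1-s}$, and \eqref{eq:tangent} follows. Otherwise $s=2$, $\alpha=9/10$ and $z\ge b\ge(2/3)^5>1/9$, so
\[
1+\beta(z-1)-z^2\bigl(1-\alpha(z-1)\bigr)=(z-1)^2\bigl(\alpha(z+1)-1\bigr)\ge0 .
\]
This proves \eqref{eq:tangent} where $w>0$. Where $w=0$ we have $z>1$, and \eqref{eq:tangent} is trivial.

If $G(e,0)>b$, then \eqref{eq:tangent} and Lemma~\ref{lem:wald} give
\[
\E[w(\sigma_e)\sigma_e^{\,r}]\le p^r\bigl(1-\beta(1-G(e,0))\bigr).
\]
If $G(e,0)\le b$, then $\sigma_e=0$ and $\Theta\le\beta=1$. In both cases Lemma~\ref{lem:key} gives $\E[w(\sigma)X_e]\le p^r$. On the other hand, $\E w(\sigma)\ge1-\alpha(\E z(\sigma)-1)\ge1$ by Lemma~\ref{lem:wald}. Hence
\[
\E\Bigl[w(\sigma)\Bigl(\sum_e\pi_eX_e-p^r\Bigr)\Bigr]\le0 .
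\]
Since $w\ge0$ and $\E w(\sigma)>0$, the corollary follows.
\end{proof}

We will use the price $c\equiv1$, for which $\Theta=L$, and the prices
\[
c_Q(\xi)=\frac{Q^2(1-\xi)}{\xi+Q^2(1-\xi)}\qquad(Q>1).
\]
Each $c_Q$ is concave and decreasing, and has
\begin{equation}\label{eq:mukappa}
\mu=\Bigl(\frac Q{Q+1}\Bigr)^2,\qquad
\kappa=\frac{2Q^2}{Q^2-1}\Bigl(1-\frac{2\ln Q}{Q^2-1}\Bigr)-2\mu .
\end{equation}

\begin{lemma}\label{lem:const}
We have $\Theta\le\beta$ in the following cases.
\begin{itemize}
\item[(a)] $\ell=r-1$, $c\equiv1$, and either $r\ge21$, or $r\ge14$ and $p=1/2$.
\item[(b)] $4\le r\le20$, $\ell=r-2$ and $c=c_Q$, with $Q$ as in Table~\ref{tab}.
\end{itemize}
\end{lemma}

This is a calculation with explicit functions of one variable, which we postpone to Section~\ref{sec:calc}. For now we need only note that the tabulated $Q$ equals $6/5$ for $r=4$, and is at least $r^2/(4(r-1))$ for $5\le r\le20$.

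\begin{proof}[Proof of Proposition \ref{prop:split}(a)]
Take $A=V$, $\ell=r-1$ and $c\equiv1$. Here $\beta=1$. The function $G$ does not depend on $t$, so there is always a last vertex. Put $V_1=S+v^*$ and $V_2=V\setminus V_1$. Then $e(V_2)\le q^rm$ always, and $e(V_1)=m\sum_e\pi_eX_e$. Apply Lemma~\ref{lem:const}(a) and Corollary~\ref{cor:outcome}.
\end{proof}

\section{Rounding the last vertex}

The next lemma says that a vertex which is shared generously enough between two classes can be given to one of them, provided that the bias is adjusted.

\begin{lemma}\label{lem:round}
Let $Q\ge r^2/(4(r-1))$, or let $r=4$ and $Q=6/5$. Let $P,\tilde P$ be polynomials of degree at most $r$ with nonnegative coefficients. Let $0<t<1$, $d,\tilde d\ge0$ and $h,\tilde h\in[0,1]$, with
\[
h\tilde h\ge Q^2(1-h)(1-\tilde h).
\]
Put $U=P(t)+hd$ and $\tilde U=\tilde P(1-t)+\tilde h\tilde d$. Then one of the following holds:
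\begin{itemize}
\item[(1)] some $\theta\in[0,t]$ satisfies $P(\theta)+d\,\frac\theta t\le U$ and $\tilde P(1-\theta)\le\tilde U$;
\item[(2)] some $\theta\in[t,1]$ satisfies $P(\theta)\le U$ and $\tilde P(1-\theta)+\tilde d\,\frac{1-\theta}{1-t}\le\tilde U$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $[j]_\lambda=1+\lambda+\dots+\lambda^{j-1}$. We first show that
\begin{equation}\label{eq:Q}
[r]_\rho\le Q\bigl(\rho^r/\lambda+[r-1]_\lambda\bigr)\qquad\text{for }0<\lambda\le1\le\rho .
\end{equation}
By monotonicity and convexity, $[r]_\rho\le\int_0^r\rho^j\,dj\le\frac r4(1+\rho^{r/2})^2$. By Cauchy--Schwarz,
\[
(1+\rho^{r/2})^2\le\bigl(\rho^r/\lambda+[r-1]_\lambda\bigr)\bigl(\lambda+1/[r-1]_\lambda\bigr).
\]
The last factor equals $1+\lambda^{r-1}/[r-1]_\lambda\le r/(r-1)$. This proves \eqref{eq:Q} for $Q\ge r^2/(4(r-1))$. For $r=4$, we have
\[
\rho^4/\lambda+[3]_\lambda\ge\rho^4+1/\lambda+\lambda+\lambda^2\ge\rho^4+1/\lambda+2\lambda-\tfrac14\ge\rho^4+\tfrac52
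\]
and $[4]_\rho\le\frac32+2\rho^2+\frac12\rho^4\le\frac65(\rho^4+\frac52)$. So \eqref{eq:Q} holds with $Q=6/5$.

Suppose that (1) and (2) both fail. Trying $\theta=t$ shows that $d,\tilde d>0$ and $h,\tilde h<1$. The hypothesis then gives $h,\tilde h>0$. Trying $\theta=0$ and $\theta=1$ shows that $\tilde P(1)>\tilde U$ and $P(1)>U$. So there are $0<\theta_1<t<\theta_0<1$ with $\tilde P(1-\theta_1)=\tilde U$ and $P(\theta_0)=U$.

Put $\lambda=\theta_1/t$ and $\rho=\theta_0/t$. Failure of (1) at $\theta_1$ means that $P(\theta_0)-P(\theta_1)<\lambda d$. Since $P(\theta)$ is a concave function of $\theta^r$,
\[
hd=P(\theta_0)-P(t)\le\frac{\rho^r-1}{\rho^r-\lambda^r}\bigl(P(\theta_0)-P(\theta_1)\bigr)<\frac{\lambda(\rho^r-1)}{\rho^r-\lambda^r}\,d .
\]
Rearranging and using \eqref{eq:Q}, we obtain
\[
\frac h{1-h}<\frac{\rho-1}{1-\lambda}\cdot\frac{[r]_\rho}{\rho^r/\lambda+[r-1]_\lambda}\le Q\,\frac{\theta_0-t}{t-\theta_1}.
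\]
Symmetrically, failure of (2) at $\theta_0$ gives $\tilde h/(1-\tilde h)<Q(t-\theta_1)/(\theta_0-t)$. The product of these two inequalities contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}(b)]
Put $\varepsilon=\Delta(H[A])/m$. We first find $S'\subseteq A$ and $\theta\in[0,1]$ with
\begin{equation}\label{eq:goal}
F(S',\theta)\le p^r+\varepsilon,\qquad G(S',\theta)\le q^r+\varepsilon .
\end{equation}
If $G(e,0)\le b$ for some $e\subseteq A$ with $|e|\le r$, take $S'=e$ and $\theta=0$; then $F(S',0)\le\varepsilon$. So assume that there is no such $e$. In particular, $\sigma>0$ almost surely.

Choose $\ell$ and $c=c_Q$ as in Lemma~\ref{lem:const}(b). By Corollary~\ref{cor:outcome}, we may fix an outcome with $\sum_e\pi_eX_e\le p^r$. Write $t=\sigma$. If there is no last vertex, then $(S,t)$ satisfies \eqref{eq:goal}. Otherwise apply Lemma~\ref{lem:round} with
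\begin{align*}
P(\theta)&=F(S,\theta),& d&=\sum_{v^*\in e\subseteq S+v^*,\ |e|<r}\pi_e\,t^{r-|e|},& h&=c_Q(\xi^*),\\
\tilde P(1-\theta)&=G(S+v^*,\theta),& \tilde d&=G(S,t)-G(S+v^*,t),& \tilde h&=\xi^* .
\end{align*}
The definition of $c_Q$ gives $h\tilde h=Q^2(1-h)(1-\tilde h)$. Also $U=\sum_e\pi_eX_e\le p^r$, and $\tilde U=q^r$ by \eqref{eq:xi}.

The edges through $v^*$ that lie inside $A$ have weight at most $\varepsilon m$. Every other edge through $v^*$ has a vertex outside $A$. Hence
\begin{align*}
F(S+v^*,\theta)&\le P(\theta)+d\,\tfrac\theta t+\varepsilon&&(\theta\le t),\\
G(S,\theta)&\le\tilde P(1-\theta)+\tilde d\,\tfrac{1-\theta}{1-t}+\varepsilon&&(\theta\ge t).
\end{align*}
So \eqref{eq:goal} holds with $S'=S+v^*$ in case (1), and with $S'=S$ in case (2).

It remains to assign the vertices outside $A$. Let $\Psi(\mathbf x)$ be the weighted sum of $\prod_{v\in e}x_v$ over the edges $e$ of $H$. Start from the vector $\mathbf x$ that equals $1$ on $S'$, $0$ on $A\setminus S'$, and $\theta$ elsewhere. Then $\Psi(\mathbf x)=mF(S',\theta)$ and $\Psi(\mathbf 1-\mathbf x)=mG(S',\theta)$.

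Suppose that two coordinates $x_u,x_v$ lie in $(0,1)$. Choose $\lambda_u,\lambda_v\ge0$, not both zero, with $\lambda_u\partial_u\Psi(\mathbf x)=\lambda_v\partial_v\Psi(\mathbf x)$. Along the direction $\lambda_u\mathbf e_u-\lambda_v\mathbf e_v$, both $\Psi(\mathbf x)$ and $\Psi(\mathbf 1-\mathbf x)$ are concave, because $\Psi$ is multilinear with nonnegative coefficients. The first has derivative zero at the current point. Move along this line in a direction in which the second has nonpositive derivative, until $x_u$ or $x_v$ reaches $\{0,1\}$. Neither function increases.

Repeat until at most one coordinate is fractional. It belongs to a vertex $v\notin A$, and rounding it changes each function by at most $d(v)$. The resulting partition has the required bounds.
\end{proof}

\section{The constants: proof of Lemma \ref{lem:const}}\label{sec:calc}

In the variables $x=t/p$ and $y=1-(x-1)/s$, we have $dt/t=dx/x$ and
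\begin{equation}\label{eq:a}
a=\frac1{rp}\,x^{r-1}\bigl((1+\alpha)y^r-\alpha\bigr)_+ .
\end{equation}
Where $a>0$,
\[
\frac xa\frac{da}{dx}=r-1-\frac{rx}{sy}\Bigl(1-\frac{\alpha}{1+\alpha}\,y^{-r}\Bigr)^{-1},
\]
and this is strictly decreasing in $x$. So $a$ attains its maximum where this expression equals $0$, and $2a+J$ attains its maximum where it equals $\ell/2$.

\paragraph{Reduction of $[2/5,1/2]$ to $p=1/2$.}
In this range $1+\alpha=s$. Since $y=(1-\frac1s)+\frac1s(2-x)$, convexity gives $sy^r-(s-1)\le(2-x)_+^r$. Thus, as a function of $x$, \eqref{eq:a} is at most $1/(2p)\le5/4$ times the corresponding function for $p=1/2$. The same factor bounds $a^*$, $L$ and $\Theta$. To cover the whole range, it therefore suffices to prove $\Theta\le4/5$ at $p=1/2$.

\paragraph{The case $p=1/2$.}
Here $a(t)=4^rt^{r-1}(1-t)^r/r$, so $a^*=a\bigl(\frac{r-1}{2r-1}\bigr)$. This decreases with $r$, since $4t(1-t)\le1$. Put $B_r=4^r(r-1)!^2/(2r-1)!$. The beta integral gives $J(0)=\ell B_r/(r-1)$.

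The maximum of $2a+J$ is at $t_0=1/3$ if $\ell=r-2$, and at some $t_0<1/3$ if $\ell=r-1$. Hence $a(t_0)\le a(1/3)=\frac3r(\frac89)^r$. Since $a'\le(r-1)a/t$, we have $J(0)-J(t_0)\ge\ell a(t_0)/(r-1)$. Therefore
\begin{equation}\label{eq:half}
L\le\frac{\ell}{r-1}B_r+\Bigl(2-\frac\ell{r-1}\Bigr)\frac3r\Bigl(\frac89\Bigr)^r .
\end{equation}
As $B_{r+1}/B_r=2r/(2r+1)$, the right side decreases with $r\ge4$ for either choice of $\ell$. For $\ell=r-2$ we also have the exact value
\begin{equation}\label{eq:halfexact}
L=\frac6r\Bigl(\frac89\Bigr)^r+\frac{r-2}{r-1}\,B_r\;\PP\bigl(\mathrm{Bin}(2r-1,\tfrac13)\le r-2\bigr).
\end{equation}

\paragraph{The case $p=1/3$, $r\ge8$.}
Here $w=(2-z)_+$, $x+2y=3$ and $xy^2\le1$. Consequently,
\[
x^{r-1}y^{2r}\le x^7y^{16}\le\bigl(\tfrac{21}{23}\bigr)^7\bigl(\tfrac{24}{23}\bigr)^{16}<1.05,\qquad
x^{r-2}y^{2r+1}\le x^6y^{17}\le\bigl(\tfrac{18}{23}\bigr)^6\bigl(\tfrac{51}{46}\bigr)^{17}<\tfrac43 .
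\]
Moreover,
\[
a=\frac3r\,x^{r-1}y^{2r}\,zw,\qquad \ell\,a\,\frac{dt}t=\frac{6\ell}{r^2}\,x^{r-2}y^{2r+1}\,w\,dz .
\]
Put $M=\max\{1.05,\,4\ell/(3r)\}$. For $z\le2$ we get $a\le\frac{3M}rz(2-z)$ and $J\le\frac{3M}r(2-z)^2$, and both vanish for $z\ge2$. Hence
\begin{equation}\label{eq:third}
a^*\le3M/r,\qquad L\le12M/r .
\end{equation}
These bounds also decrease with $r$.

\paragraph{Proof of (a).}
Here $\Theta=L$ and $\ell=r-1$. The right side of \eqref{eq:half} is less than $0.998$ at $r=14$ and less than $0.791$ at $r=21$. For $p=1/3$ and $r\ge21$, \eqref{eq:third} gives $L\le16/r<1$.

\paragraph{Proof of (b).}
Now $\ell=r-2$. For $p=1/3$ and $4\le r\le7$ we evaluate the two maxima directly. On its support, \eqref{eq:a} is a polynomial in $x$, with $y=(3-x)/2$, and so is $2a+J$. The maxima, to the precision shown, are as follows.
\[
\begin{array}{cc|cc|cc}
r&\alpha&\text{maximizer $x$ of }a&a^*&\text{maximizer $x$ of }2a+J&L\\\hline
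4&0.9&0.92&0.773&0.77&2.074\\
5&0.9&0.95&0.611&0.79&1.748\\
6&1&0.96&0.511&0.80&1.525\\
7&1&0.97&0.435&0.81&1.344
\end{array}
\]
Table~\ref{tab} collects the resulting upper bounds. For $r\le7$ it uses these values and \eqref{eq:halfexact}. For $r\ge8$ it uses \eqref{eq:half} and \eqref{eq:third} at the smallest $r$ in each row. By \eqref{eq:mukappa}, $\kappa<0.55$ for each of the eight values of $Q$, so $\Theta\le\mu L+0.55\,a^*$.

\begin{table}[ht]
\centering
\begin{tabular}{ccc|ccc|cccc}
&&&\multicolumn{3}{c|}{$p=1/2$}&\multicolumn{4}{c}{$p=1/3$}\\
$r$&$Q$&$\mu\le$&$a^*\le$&$L\le$&$\Theta\le$&$a^*\le$&$L\le$&$\Theta\le$&$\beta$\\\hline
4&1.2&0.298&0.538&1.633&0.783&0.78&2.08&1.05&1.1\\
5&1.6&0.379&0.423&1.459&0.786&0.62&1.76&1.01&1.1\\
6&1.8&0.414&0.349&1.334&0.745&0.52&1.53&0.92&1\\
7&2.05&0.452&0.297&1.239&0.724&0.44&1.35&0.86&1\\
8&2.3&0.486&0.259&1.259&0.755&0.40&1.58&0.99&1\\
9--10&2.8&0.543&0.229&1.179&0.767&0.35&1.40&0.96&1\\
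11--14&3.8&0.627&0.187&1.056&0.765&0.30&1.20&0.92&1\\
15--20&5.3&0.708&0.136&0.894&0.708&0.24&0.93&0.80&1
\end{tabular}
\caption{The constants for $\ell=r-2$ and $c=c_Q$.}\label{tab}
\end{table}

In every row, $\Theta<4/5$ at $p=1/2$ and $\Theta<\beta$ at $p=1/3$. This proves Lemma~\ref{lem:const}, and completes the proofs of Theorems \ref{thm:main} and \ref{thm:exact}. \qed

\section{Uniformity is necessary}

Bollob\'as and Scott \cite{BS02} also conjectured that a hypergraph with $m_j$ edges of size $j$, for $1\le j\le r$, has a bipartition in which each class meets at least $\sum_j(1-2^{-j})m_j-o(m)$ edges, where $m=\sum_jm_j$. Equivalently, each class spans at most $\sum_j2^{-j}m_j+o(m)$ edges. Lin and Zeng \cite{LZ2} proved this for $r=3$.

\begin{proposition}
The non-uniform conjecture is false for every $r\ge6$.
\end{proposition}

\begin{proof}
Take a set $W$ of $n$ vertices and one further vertex $v$, and put $M=\binom n2$. The edges are the $M$ triples containing $v$, together with $16M$ distinct $6$-subsets of $W$ chosen uniformly at random. The conjectured bound on the number of edges spanned is $(3/8+o(1))M$.

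By Hoeffding's inequality, the number of $6$-edges in a given subset of $W$ deviates from its mean by more than $n^{7/4}$ with probability $\exp(-\Omega(n^{3/2}))$. By a union bound, we may assume that every set of $tn$ vertices of $W$ spans $(16t^6+o(1))M$ such edges, uniformly in $t$.

Consider a bipartition in which the class of $v$ contains $tn$ vertices of $W$. Its classes span $(t^2+16t^6+o(1))M$ and $(16(1-t)^6+o(1))M$ edges. If $t\ge0.465$, the first coefficient exceeds $0.3779$. If $t\le0.465$, the second exceeds $0.3751$. Both numbers are greater than $3/8$.
\end{proof}

We have not determined the smallest uniformity for which Theorem~\ref{thm:exact} holds. The triangle shows that it fails for $r=2$. We conjecture that $g_k(H)\le m/k^r$ for every $r\ge3$.

\begin{thebibliography}{99}

\bibitem{AS} A.~A.~Ageev and M.~I.~Sviridenko, Pipage rounding: a new method of constructing algorithms with proven performance guarantee, \emph{J. Comb. Optim.} 8 (2004), 307--328.

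\bibitem{BS97} B.~Bollob\'as and A.~D.~Scott, Judicious partitions of hypergraphs, \emph{J. Combin. Theory Ser. A} 78 (1997), 15--31.

\bibitem{BS99} B.~Bollob\'as and A.~D.~Scott, Exact bounds for judicious partitions of graphs, \emph{Combinatorica} 19 (1999), 473--486.

\bibitem{BS02} B.~Bollob\'as and A.~D.~Scott, Problems and results on judicious partitions, \emph{Random Structures Algorithms} 21 (2002), 414--430.

\bibitem{CK} D.~Cherkashin and J.~Kozik, A note on random greedy coloring of uniform hypergraphs, \emph{Random Structures Algorithms} 47 (2015), 407--413.

\bibitem{HWY} J.~Hou, S.~Wu and G.~Yan, On judicious partitions of uniform hypergraphs, \emph{J. Combin. Theory Ser. A} 141 (2016), 16--32.

\bibitem{LLS} C.~Lee, P.-S.~Loh and B.~Sudakov, Judicious partitions of directed graphs, \emph{Random Structures Algorithms} 48 (2016), 147--170; arXiv:1305.2986.

\bibitem{LZ1} S.~Lin and Q.~Zeng, The $O(m^{2/3})$ error term for judicious partitions of 3-uniform hypergraphs, arXiv:2610.09864 (2026).

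\bibitem{LZ2} S.~Lin and Q.~Zeng, On several judicious partitioning problems of graphs and hypergraphs, arXiv:2610.19800 (2026).

\bibitem{LZ3} S.~Lin and Q.~Zeng, Judicious $r$-partitions of $r$-uniform hypergraphs, arXiv:2611.13660 (2026).

\bibitem{Lorden} G.~Lorden, On excess over the boundary, \emph{Ann. Math. Statist.} 41 (1970), 520--527.

\bibitem{Pluhar} A.~Pluh\'ar, Greedy colorings of uniform hypergraphs, \emph{Random Structures Algorithms} 35 (2009), 216--221.

\bibitem{Scott} A.~Scott, Judicious partitions and related problems, in \emph{Surveys in Combinatorics 2005}, London Math. Soc. Lecture Note Ser. 327, Cambridge Univ. Press, 2005, 95--117.

\bibitem{cuts} \emph{Optimally large cuts in both directions}, arXiv:2610.21381 (2026).

\end{thebibliography}
\end{document}
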